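\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,cite,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\bA}{\bar{\mathcal{A}}_{p}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\spt}{spt}
\allowdisplaybreaks

\title[Singular sets of the degenerate area functional]{Singular sets of the degenerate area functional: minimal laminations and the sharp dimension $n-2/p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
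\subjclass[2020]{35B65, 35J70, 35J93, 49Q05}
\keywords{Regularity, nonuniform ellipticity, linear growth, minimal laminations}

\begin{document}

\begin{abstract}
The singular set $\Sigma$ of a $BV$-minimizer of $\int(1+|Dw|^{p})^{1/p}\dx$, $p>2$, is shown to be a union of area-minimizing hypersurfaces, with $\dist(\cdot,\Sigma)^{-2/p}$ locally integrable. For $n\le7$ this leads to a complete local characterization of singular sets. For every $n\ge2$, the Hausdorff dimensions of nonempty singular sets fill exactly the interval $[n-1,n-2/p]$, and smooth Dirichlet data on smooth domains can produce jumps and Cantor parts.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\noindent By the gradient estimates of Bombieri \& De Giorgi \& Miranda \cite{bdm} and Ladyzhenskaya \& Ural'tseva \cite{lu}, minimizers of
\[
\mathcal{A}_{p}(w;\Omega):=\int_{\Omega}A(Dw)\dx,\qquad A(z):=(1+|z|^{p})^{1/p},\qquad \Omega\subset\R^{n},
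\]
are locally Lipschitz when $1<p\le2$. De Filippis \cite{df} recently proved that this fails for every $p>2$, even with smooth domain and datum. Her minimizer lies in $C^{0,1-2/p}$, has gradient in $L^{p/2,\infty}$, and is singular on a piece of a hyperplane. Here we determine which sets can be singular, and how strong the singularities can be.

Let $\bA$ be the extension of $\mathcal{A}_{p}$ to $BV$. The \emph{singular set} $\Sigma$ of a minimizer $v$ consists of the points having no neighborhood in which $v$ is Lipschitz. The remaining terminology is fixed in Section \ref{s.pre}. Our first result applies to all minimizers.

\begin{theorem}\label{t.1}
Let $n\ge2$, $p>2$, and let $v\in BV_{\loc}(\Omega)$ be a local minimizer of $\bA$. Then $\Sigma$ is the set of non-Lebesgue points of $\nabla v$, and the following hold.
\begin{enumerate}[\rm(i)]
\item If $x_{0}\in\Sigma$ and $B_{2R}(x_{0})\Subset\Omega$, there is a set $F$ of least perimeter in $B_{R}(x_{0})$ with $x_{0}\in\partial F\subset\Sigma$. These leaves $\partial F$ can be chosen so that any two agree near each common point. If $n\le7$, then $\Sigma$ is a minimal lamination.
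\item We have $\Ha^{n-2/p}(\Sigma)=0$. More precisely, whenever $B_{3R}\Subset\Omega$,
\begin{equation}\label{main}
\int_{B_{R}}\left(\frac{R}{\dist(x,\Sigma)}\right)^{2/p}\dx\le c(n,p)\,\bA(v;B_{3R}).
\end{equation}
\item If $v\in W^{1,1}(\Omega)$ and $|\{|Dv|>\lambda\}|=o(\lambda^{-p/2})$ as $\lambda\to\infty$, then $\Sigma=\emptyset$.
\end{enumerate}
\end{theorem}

\noindent By (i) and (iii), the example in \cite{df} has the smallest singular set and the best gradient integrability that a non-Lipschitz minimizer can have. The second result is the converse of (i)--(ii).

\begin{theorem}\label{t.2}
Let $n\ge2$ and $p>2$.
\begin{enumerate}[\rm(i)]
\item Let $\Sigma$ be a minimal lamination near $x_{0}\in\Sigma$, with $\dist(\cdot,\Sigma)^{-2/p}$ integrable near $x_{0}$. Then, in a neighborhood of $x_{0}$, $\Sigma$ is the singular set of a continuous local minimizer of class $W^{1,1}$.
\item For every $d\in[n-1,n-2/p]$ and every bounded Lipschitz domain $\Omega$, there is a datum in $C(\bar\Omega)\cap W^{1,1}(\Omega)$ whose generalized minimizer is unique and has a singular set of Hausdorff dimension $d$.
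\end{enumerate}
\end{theorem}

\noindent Thus, for $n\le7$, \emph{a closed set $\Sigma$ is locally the singular set of a minimizer if and only if it is a minimal lamination and $\dist(\cdot,\Sigma)^{-2/p}\in L^{1}_{\loc}$}. For $n\ge8$ the leaves in Theorem \ref{t.1} might have singular points, and we prove no converse at such points. The dimension bounds are optimal for every $n$.

The data in Theorem \ref{t.2} are not smooth. With smooth data, as in \cite{df}, we obtain the following.

\begin{theorem}\label{t.3}
Let $n\ge2$ and $p>2$. For each of the properties below there are a bounded domain $\Omega\subset\R^{n}$ with smooth boundary and $v_{0}\in C^{\infty}(\bar\Omega)$ such that the generalized minimizer $v$ with datum $v_{0}$ is unique and has that property.
\begin{enumerate}[\rm(a)]
\item $v\in C(\bar\Omega)$, $v=v_{0}$ on $\partial\Omega$, and $Dv$ has a nonzero Cantor part in $\Omega$.
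\item $v$ jumps across a hyperplane inside $\Omega$.
\item $v\in C(\bar\Omega)\cap(v_{0}+W^{1,1}_{0}(\Omega))$, but on some compact subset of $\Omega$ the function $\Phi(|Dv|)$ is not integrable and no multiple of $\varpi$ is a modulus of continuity for $v$. Here the increasing superlinear function $\Phi\ge0$ and the modulus $\varpi$ are arbitrary and given in advance.
\end{enumerate}
\end{theorem}

\subsection{Singular minimizers at linear growth}
Outside the unit ball, $A$ is $\mu$-elliptic with $\mu=p+1$, that is,
\[
(1+|z|)^{-\mu}\,\mathbb{I}\lesssim\partial^{2}A(z)\lesssim(1+|z|)^{-1}\,\mathbb{I}.
\]
Bounded minimizers of $\mu$-elliptic integrals belong to $W^{1,1}$ if $\mu\le3$, see Bildhauer \cite{bil} and Beck \& Schmidt \cite{bs}. For $\mu>3$, jumps caused by an $x$-dependent coefficient go back to Giaquinta \& Modica \& Sou\v{c}ek \cite{gms}.

In the autonomous case, the closest result besides \cite{df} is due to Gmeineder \cite{gme}. For each $\mu>3$ he builds a nonradial integrand in the plane with a minimizer that jumps across a line. He leaves open whether Cantor parts can occur, and whether radial symmetry forces $W^{1,1}$-regularity. Theorem \ref{t.3} and Remark \ref{r.mu} answer both questions.

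The singular sets in \cite{df,gme} have dimension $n-1$. In the opposite direction, partial regularity \cite{ag,sch} gives $|\Sigma|=0$. The dimension estimates that we know of, such as \cite{fps}, do not reach the range $\mu>3$. In the plane, Theorem \ref{t.1}(i) is a dual counterpart of the propagation of light segments in the Born--Infeld model, see Bartnik \& Simon \cite{bsi} and De Filippis \& Mingione \cite{dm}.

\subsection{Techniques}
We approximate $v$ by $C^{1}$-solutions and study the part of their graphs on which the gradients blow up. A cut-off argument in the spirit of Korevaar \cite{kor} shows that each horizontal slice of this blow-up set obeys the maximum principle for minimal hypersurfaces. It is therefore an $(n-1,0)$-set in the sense of White \cite{whi}.

The stress $\sigma=\partial A(\nabla v)$ belongs to $W^{1,2}_{\loc}$, as is familiar from the work of Seregin and Bildhauer \cite{bil}. Consequently a slice is flat at scale $r$ outside $o(r^{2-n})$ balls. This is just enough to produce a function of least gradient whose derivative lives on the slice, and its level sets are the leaves. See \cite{bac} for the relation between such functions and laminations. Estimate \eqref{main} then follows from Hardy's inequality for $A(\nabla v)^{(1-p)/2}$. Size estimates for zero sets of Sobolev functions with an integrable negative power appear in \cite{jl,dp}.

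For the converse, we fill each gap of the lamination with a solution whose slope is infinite on both bounding leaves. A gap of width $\ell$ can be filled with oscillation of order $\ell^{1-2/p}$, and the pieces can be glued when these oscillations are summable. Two ideas come from \cite{df}: to factor out the singularity and apply the Cauchy--Kovalevskaya theorem, and to let $\partial\Omega$ touch the singular set to infinite order. We work in hodograph variables instead of passing to the dual problem, which permits curved leaves in every dimension.

\subsubsection*{Organization of the paper}
Section \ref{s.pre} contains background material and Section \ref{s.reg} the estimates for $C^{1}$-solutions. Theorem \ref{t.1} is proved in Section \ref{s.sing}. In Section \ref{s.lay} we construct and glue the layers, and in Section \ref{s.fin} we deduce Theorems \ref{t.2} and \ref{t.3}.

\section{Preliminaries}\label{s.pre}

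\subsection{Notation}
From now on $p>2$ and $q:=p/(p-1)$. Constants $c\ge1$ depend on $n$ and $p$, and on the objects kept fixed in the argument at hand. We write $x=(x',y)\in\R^{n-1}\times\R$. Balls and derivatives in $\R^{n-1}$ are denoted by $B'_{r}$ and $D'$. For $w\in BV$ we write $Dw=\nabla w\,\mathcal{L}^{n}+D^{s}w$, and for a set $F$ of finite perimeter we put $\partial F:=\spt D1_{F}$.

A \emph{minimal graph} over $B'_{r}$ is a solution $f$ of the minimal surface equation in $B'_{r}$ with $|D'f|\le1$. We identify $f$ with its graph. A relatively closed set is a \emph{minimal lamination} near $x_{0}$ if, after a rigid motion taking $x_{0}$ to $0$, it agrees near $0$ with a union of pairwise disjoint minimal graphs over a common ball $B'_{r}$.

\subsection{The integrand and its minimizers}
For $z\ne0$ put $t=|z|$, $e=z/t$, $\theta=1/A(z)$ and $\rho=(p-1)\theta^{p}$. Then $\partial A(z)=(t\theta)^{p-1}e$, and
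\begin{gather}
|\partial A(z)|^{q}+\theta^{p}=1,\qquad |z|\le A(z)=\ip{\partial A(z)}{z}+\theta^{p-1},\label{id}\\
\partial^{2}A(z)=(t\theta)^{p-2}\,\theta\,\big(\mathbb{I}-(1-\rho)\,e\otimes e\big).\label{hess}
\end{gather}
Set $\bA(w;U):=\int_{U}A(\nabla w)\dx+|D^{s}w|(U)$. A \emph{local minimizer} minimizes $\bA$ with respect to compactly supported $BV$-perturbations. On a bounded Lipschitz domain, a \emph{generalized minimizer} with datum $v_{0}$ is a minimizer in $BV(\Omega)$ of
\begin{equation}\label{dir}
\bA(w;\Omega)+\int_{\partial\Omega}|w-v_{0}|\dd\Ha^{n-1}.
\end{equation}
If $v$ is a local minimizer and $\sigma=\partial A(\nabla v)$, the variations $v+\tau\eta$ and $v+\tau\eta v$, with $\eta\in C_{c}^{\infty}(\Omega)$, give
\begin{equation}\label{euler}
\diver\sigma=0,\qquad \int\eta\ip{\sigma}{\nabla v}\dx+\int\eta\dd|D^{s}v|=-\int v\ip{\sigma}{D\eta}\dx.
\end{equation}
A \emph{regular solution} is a weak solution $u\in C^{1}$ of $\diver\partial A(Du)=0$. It is smooth in $\{Du\ne0\}$. Locally Lipschitz weak solutions are regular by \cite{tol}, since for bounded gradients the equation is of $p$-Laplace type. Solutions and minimizers are preserved by $u\mapsto r^{-1}(u(x_{0}+r\,\cdot)-s)$.

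\subsection{Calibrated sets}
We use the following facts on sets $F$ of least perimeter, see \cite{giu}. In balls $B_{r}$ centered on $\partial F$, the perimeter is comparable to $r^{n-1}$, and both $F$ and its complement have volume comparable to $r^{n}$. Such sets are compact in $L^{1}_{\loc}$, with local Hausdorff convergence of the boundaries. For $n\le7$ the boundaries are smooth and obey uniform interior curvature bounds. Finally, if $F_{1}\subset F_{2}$ have least perimeter, their boundaries agree near any common point, by Simon's maximum principle \cite{sim87}.

Let $|\sigma|\le1$ and $\diver\sigma=0$. For $f\in BV_{\loc}$ and $0\le\eta\in C^{\infty}_{c}$, mollification gives
\begin{equation}\label{cal}
-\int f\ip{\sigma}{D\eta}\dx\le\int\eta\dd|Df|.
\end{equation}
We call $f$ \emph{calibrated} by $\sigma$ if equality always holds, and we call a set $F$ calibrated if $1_{F}$ is. By \eqref{cal}, calibrated sets have least perimeter. Their $L^{1}_{\loc}$-limits are calibrated by lower semicontinuity. By the coarea formula, almost all superlevel sets of a calibrated function are calibrated.

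\begin{lemma}\label{l.nocross}
If $F_{1},F_{2}$ are calibrated by $\sigma$, then $\partial F_{1}$ and $\partial F_{2}$ agree near any common point.
\end{lemma}
\begin{proof}
We have $|D1_{F_{1}\cap F_{2}}|+|D1_{F_{1}\cup F_{2}}|\le|D1_{F_{1}}|+|D1_{F_{2}}|$, and the left-hand side of \eqref{cal} is linear in $f$. Hence equality holds, and $F_{1}\cap F_{2}$ and $F_{1}\cup F_{2}$ are calibrated. A common point lies on the boundary of one of these two sets. Apply Simon's maximum principle to that set and each $F_{i}$.
\end{proof}

\subsection{The Cauchy--Kovalevskaya theorem}\label{ss.ck}
Consider the problem $\partial_{1}^{2}\gamma=\mathcal{G}$, with $\gamma=\partial_{1}\gamma=0$ on $\{x_{1}=0\}$. Here $\mathcal{G}$ depends on the independent variables, on $\gamma$, and on its derivatives of order at most two other than $\partial_{1}^{2}\gamma$. Suppose that $\mathcal{G}$ is holomorphic and bounded by $M$ on a polydisc of radius $r$ about the origin. The method of majorants \cite[Chapter 3]{joh} gives a unique holomorphic solution, on a polydisc and with a bound that depend only on $M$, $r$ and the dimension.

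\section{Estimates for regular solutions}\label{s.reg}

\noindent This section collects estimates whose constants do not depend on the size of the gradient. Here $u$ is a regular solution, the quantities $t,e,\theta,\rho$ are evaluated at $Du$, and
\[
\sigma:=\partial A(Du),\qquad g:=\theta^{(p-1)/2}.
\]

\subsection{Energy estimates}

\begin{lemma}\label{l.dens}
If $u$ is defined in $B_{2r}(x_{0})$, then for all $s\in\R$ and $\lambda>0$
\begin{gather}
\int_{B_{r}(x_{0})\cap\{|u-s|<\lambda\}}A(Du)\dx\le c(\lambda r^{n-1}+r^{n}),\label{area}\\
|B_{r}(x_{0})\cap\{\pm(u-u(x_{0}))>-r\}|\ge r^{n}/c.\label{dens}
\end{gather}
\end{lemma}
\begin{proof}
Let $w=\min\{(u-h)_{+},\delta\}$ and let $\eta\ge0$ be a cut-off function. Testing the equation with $\eta w$ and using \eqref{id}, we find
\[
\int_{\{h<u<h+\delta\}}\eta A(Du)\dx\le\int_{\{u>h\}}(\delta|D\eta|+\eta)\dx,
\]
which gives \eqref{area}. For \eqref{dens}, assume $r=1$, $x_{0}=0$ and $u(0)=0$. Put $r_{i}=2^{-1}+2^{-i-1}$ and $m_{i}=|B_{r_{i}}\cap\{u>-r_{i}\}|$. Take $h=-r_{i}$ and $\delta=r_{i}-r_{i+1}$, with $\eta$ a cut-off between $B_{r_{i+1}}$ and $B_{r_{i}}$. Sobolev's inequality for $\eta w$ gives $m_{i+1}^{1-1/n}\le c2^{i}m_{i}$. If $m_{0}$ were small, then $m_{i}\to0$, contradicting $u(0)=0$. The same applies to $-u$.
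\end{proof}

\begin{lemma}\label{l.cacc}
We have $\sigma,g\in W^{1,2}_{\loc}$. For $\lambda\ge0$ and Lipschitz $\eta$ with compact support,
\begin{equation}\label{cacc}
\begin{split}
\int_{\{t>\lambda\}}\eta^{2}(|D\sigma|^{2}+|Dg|^{2})\dx&\le c\int_{\{t>\lambda\}}t^{2}\ip{\partial^{2}A(Du)D\eta}{D\eta}\dx\\
&\le c\int_{\{t>\lambda\}}t|D\eta|^{2}\dx.
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
In $\{t>0\}$ let $\mathcal{Q}:=\sum_{i}\ip{\partial^{2}A(Du)D\partial_{i}u}{D\partial_{i}u}$. The eigenvalues in \eqref{hess} lie between $(t\theta)^{p-2}\theta^{p+1}$ and $(p-1)(t\theta)^{p-2}\theta$. Also $|Dg|\le c\,\theta^{(p+1)/2}(t\theta)^{p-1}|Dt|$ and $t\theta\le1$. Therefore $|D\sigma|^{2}+|Dg|^{2}\le c\mathcal{Q}$.

Differentiate the equation in $x_{i}$, test with $\eta^{2}h(t)\partial_{i}u$, and sum over $i$. Here $h\ge0$ is Lipschitz, nondecreasing, and vanishes near $[0,\lambda]$. The term containing $h'$ is nonnegative, so Cauchy--Schwarz gives
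\[
\int\eta^{2}h\mathcal{Q}\dx\le4\int h\,t^{2}\ip{\partial^{2}A(Du)D\eta}{D\eta}\dx.
\]
Now let $h\uparrow1_{(\lambda,\infty)}$. Finally, $\sigma$ and $1-g$ are continuous and vanish on $\{t=0\}$, so the case $\lambda=0$ shows that they lie in $W^{1,2}_{\loc}$.
\end{proof}

\subsection{Solutions with almost constant stress}
The next proof uses the isoperimetric inequality on the graph, as in \cite{bdm,lu}.

\begin{lemma}\label{l.eps}
For each $M\ge1$ there is $\eps(n,p,M)>0$ with the following property. If $u$ is defined in $B_{2}$, $u(0)=0$, and $\int_{B_{1}\cap\{|u|<1\}\cap\{t>M\}}t\dx\le\eps$, then $|Du(0)|\le M+1$.
\end{lemma}
\begin{proof}
Let $G$ be the graph of $u$ and let $f\ge0$ be Lipschitz with compact support in $B_{2}$. For almost every $\tau>0$, the part of $G$ above $\{f>\tau\}$ is an integral current $T$. By the isoperimetric inequality \cite[\S30]{sim83}, its boundary also bounds a current $T'$ with compact support in $B_{2}\times\R$ and $\mathbf{M}(T')\le c\,\mathbf{M}(\partial T)^{n/(n-1)}$.

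The field $(-\sigma,\theta^{p-1})$ is continuous, bounded by $2$, and divergence-free in $B_{2}\times\R$. So it has the same flux through $T$ and $T'$. By \eqref{id}, this flux is $\int_{\{f>\tau\}}A(Du)\dx\ge\mathbf{M}(T)/2$. Thus $\mathbf{M}(T)\le c\,\mathbf{M}(\partial T)^{n/(n-1)}$, and the coarea formula on $G$ yields
\begin{equation}\label{sob}
\int_{0}^{\infty}\Ha^{n}(G\cap\{f>\tau\})^{1-1/n}\dd\tau\le c\int_{G}|\nabla_{G}f|\dd\Ha^{n}.
\end{equation}

Put $\lambda_{i}=M+1-2^{-i}$, $r_{i}=2^{-1}+2^{-i-1}$ and $U_{i}=B_{r_{i}}\cap\{|u|<r_{i}\}$. Let $m_{i}$ be the area of $G$ above $U_{i}\cap\{t>\lambda_{i}\}$. Let $\eta=\eta_{1}(x)\eta_{2}(u)$ be a cut-off between $U_{i+1}$ and $U_{i}$ with $|D\eta_{1}|+|\eta_{2}'|\le c2^{i}$. Then $|\nabla_{G}\eta|\le c2^{i}$. Moreover, by \eqref{hess}, for $t\ge1$ we have
\[
t^{2}\ip{\partial^{2}A(Du)D\eta}{D\eta}\le c4^{i}(t+t^{3-p})\le c4^{i}t.
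\]
On $\{M<t<M+1\}$ we have $|Dt|\le c|Dg|$. Hence \eqref{cacc} gives $\int_{\{\lambda_{i}<t<\lambda_{i+1}\}}\eta^{2}|Dt|^{2}\dx\le c4^{i}m_{i}$.

Apply \eqref{sob} to $f=\eta\min\{(t-\lambda_{i})_{+},2^{-i-1}\}$ and use Cauchy--Schwarz. This gives $m_{i+1}^{1-1/n}\le c4^{i}m_{i}$. For small $\eps$ it follows that $m_{i}\to0$, so $t\le M+1$ near $0$.
\end{proof}

\begin{lemma}\label{l.dich}
Let $u_{j}$ be regular solutions in $B_{R}$ with $u_{j}(0)=0$. Suppose that $\sigma_{j}=\partial A(Du_{j})$ converges in $L^{1}(B_{R})$ to a constant $\xi$.
\begin{enumerate}[\rm(a)]
\item If $|\xi|<1$, then $Du_{j}(0)$ is bounded.
\item If $|\xi|=1$, then $u_{j}\to\pm\infty$ locally uniformly in $B_{R}\cap\{\pm\ip{x}{\xi}>0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may take $R=2$. Let $w_{j}$ be the truncation of $u_{j}$ at the levels $\pm T$, and let $0\le\eta\in C_{c}^{\infty}(B_{2})$.

(a) Take $T=1$. Write $\xi=\partial A(z_{0})$ and put $M=|z_{0}|+1$. By strict convexity, $\ip{\partial A(z)-\xi}{z-z_{0}}$ is nonnegative, and it is at least $|z|/c$ for $|z|\ge M$. On the other hand,
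\begin{multline*}
\int_{\{|u_{j}|<1\}}\eta\ip{\sigma_{j}-\xi}{Du_{j}-z_{0}}\dx\\
=-\int w_{j}\ip{\sigma_{j}-\xi}{D\eta}\dx-\int_{\{|u_{j}|<1\}}\eta\ip{\sigma_{j}-\xi}{z_{0}}\dx\to0.
\end{multline*}
So Lemma \ref{l.eps} applies for large $j$.

(b) By \eqref{id}, $\theta_{j}\to0$ in measure. By \eqref{area}, the $w_{j}$ are bounded in $W^{1,1}_{\loc}$, and $|\{|u_{j}|<T\}|\to0$ locally. Any $L^{1}$-limit $w$ of a subsequence thus takes only the values $\pm T$. Using \eqref{id} again,
\[
\int\eta\dd|Dw|\le\liminf_{j}\int\eta\big(\ip{\sigma_{j}}{Dw_{j}}+\theta_{j}^{p-1}\big)\dx=-\int w\ip{\xi}{D\eta}\dx.
\]
Hence $Dw=\xi|Dw|$, so $w$ is a nondecreasing function of $\ip{x}{\xi}$. By \eqref{dens} at the origin, $w$ takes both values on sets of positive measure in every ball about $0$. Therefore $w=T\operatorname{sgn}\ip{x}{\xi}$.

Suppose now that $u_{j}(x_{j})\le T/2$ along a subsequence, with $x_{j}\to x\in B_{2}$ and $\ip{x}{\xi}>0$. Then \eqref{dens} at $x_{j}$, for a small fixed radius, contradicts $w_{j}\to T$ near $x$. Since $T$ is arbitrary, this proves the claim on one side. The other side is symmetric.
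\end{proof}

\subsection{A supersolution}
In $\{t>0\}$ define $Lf:=\Delta f-(1-\rho)\ip{D^{2}f\,e}{e}$. This operator is elliptic, and $Lu=0$.

\begin{lemma}\label{l.super}
We have $L\theta\le0$ in $\{t>0\}$.
\end{lemma}
\begin{proof}
Compute at a point where $e=e_{n}$, with subscripts denoting derivatives. There $t_{i}=u_{ni}$ and $t_{ij}=u_{nij}+t^{-1}\sum_{\alpha<n}u_{\alpha i}u_{\alpha j}$. Differentiating $Lu=0$ in $x_{n}$ gives $Lu_{n}=-\rho't_{n}^{2}+2(1-\rho)|D't|^{2}/t$. Hence
\[
Lt\ge-\rho't_{n}^{2}+(2-\rho)|D't|^{2}/t.
\]
Write $A(z)=a(|z|)$. Then $a''=\rho a'/t$, $-\rho'=p\rho a'/a$ and $ta'\le a$. Therefore
\[
L(a(t))\ge\frac{p\rho(a')^{2}}{a}\,t_{n}^{2}+\frac{2a'}{t}|D't|^{2}\ge\frac{2(a')^{2}}{a}\big(|D't|^{2}+\rho t_{n}^{2}\big),
\]
which is equivalent to $L(1/a(t))\le0$.
\end{proof}

\section{The singular set: proof of Theorem \ref{t.1}}\label{s.sing}

\noindent In this section $v$ is a local minimizer, and $\sigma,\theta,g$ are evaluated at $\nabla v$. We fix a ball $B\Subset\Omega$ and describe $\Sigma\cap B$ as a blow-up set. We then extract the leaves and prove the size estimates.

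\subsection{Approximation and the blow-up set}\label{ss.app}
Let $v_{k}$ be mollifications of $v$. Smooth data on a ball satisfy the bounded slope condition, so there is a Lipschitz minimizer $u_{k}$ of $\mathcal{A}_{p}(\cdot\,;B)$ with $u_{k}=v_{k}$ on $\partial B$, see \cite[Chapter 1]{giu03}. It is a regular solution, and we attach the index $k$ to the associated quantities. By Jensen's inequality,
\begin{equation}\label{en}
\limsup_{k}\int_{B}A(Du_{k})\dx\le\bA(v;\bar B).
\end{equation}
So the $u_{k}$ are bounded in $L^{1}(B)$, and by \eqref{dens} they are locally uniformly bounded.

The convex function $b(x,z):=A(z)-\theta(x)^{p-1}-\ip{\sigma(x)}{z}$ of $z$ is nonnegative, and vanishes only at $z=\nabla v(x)$. Take $\eta\in C_{c}^{\infty}(\Omega)$ with $\eta\ge1_{B}$. Since $u_{k}$ is minimal and $\diver\sigma=0$,
\[
\int_{B}b(x,Du_{k})\dx\le\int\eta\,b(x,Dv_{k})\dx=\int\eta\big(A(Dv_{k})-\theta^{p-1}\big)\dx+\int v_{k}\ip{\sigma}{D\eta}\dx.
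\]
The right-hand side tends to zero, by Jensen's inequality, \eqref{id} and \eqref{euler}. After passing to a subsequence, $Du_{k}\to\nabla v$ almost everywhere in $B$. Lemma \ref{l.cacc} and \eqref{en} now give $\sigma,g\in W^{1,2}_{\loc}(B)$ and
\begin{equation}\label{cacc2}
\int\eta^{2}|Dg|^{2}\dx\le c\|D\eta\|_{\infty}^{2}\,\bA(v;\bar B)\qquad\text{for }\eta\in C_{c}^{\infty}(B).
\end{equation}

Pass to a further subsequence along which the graphs of $(u_{k},\theta_{k})$ converge in the sense of Kuratowski. Let $S$ be the set of $(x,s)\in B\times\R$ for which there are $x_{k}\to x$ with $u_{k}(x_{k})\to s$ and $\theta_{k}(x_{k})\to0$. Then $S$ is relatively closed, and it contains every point obtained in this way along a subsequence. Put $S_{s}:=\{x\colon(x,s)\in S\}$.

\begin{lemma}\label{l.S}
\begin{enumerate}[\rm(a)]
\item If $x_{0}\in S_{s}$ is a Lebesgue point of $\sigma$, then $|\sigma(x_{0})|=1$.
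\item For each $\delta>0$ there is $\eps(\delta)>0$ with the following property. If $x_{0}\in S_{s}$, $B_{12r}(x_{0})\subset B$ and $\int_{B_{12r}(x_{0})}|D\sigma|^{2}\dx\le\eps(\delta)r^{n-2}$, then there is a unit vector $\xi$ such that, for all large $k$,
\begin{equation}\label{flat}
\pm(u_{k}-s)>r\quad\text{in }B_{10r}(x_{0})\cap\{\pm\ip{x-x_{0}}{\xi}>\delta r\}.
\end{equation}
\item The sets $\Sigma\cap B$ and $\bigcup_{s}S_{s}$ both equal the set of non-Lebesgue points of $\nabla v$ in $B$. In particular $|\Sigma|=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $x_{j}\in S_{s_{j}}$, and that the mean of $|\sigma-\xi|$ over $B_{12r_{j}}(x_{j})$ tends to zero for some constant $\xi$. For any sufficiently large indices $k_{j}$, we can choose points $z_{j}$ with
\[
|z_{j}-x_{j}|+|u_{k_{j}}(z_{j})-s_{j}|\le r_{j}/j,\qquad|Du_{k_{j}}(z_{j})|\ge j.
\]
Moreover, the functions $r_{j}^{-1}(u_{k_{j}}(z_{j}+r_{j}\,\cdot)-u_{k_{j}}(z_{j}))$ satisfy the assumptions of Lemma \ref{l.dich} in $B_{11}$. Hence $|\xi|=1$, and for large $j$ property \eqref{flat} holds for $(x_{j},s_{j},r_{j},k_{j})$. This proves (a). Together with Poincar\'e's inequality, it proves (b) by contradiction.

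If $x_{0}$ lies in no $S_{s}$, then the $Du_{k}$ are uniformly bounded near $x_{0}$. So $\nabla v$ is bounded there, and $|\sigma|\le\kappa<1$. For $\eta\ge0$ supported near $x_{0}$, \eqref{euler} gives
\[
\int\eta\dd|D^{s}v|=\lim_{k}\int\eta\ip{\sigma}{Dv_{k}-\nabla v}\dx\le\kappa\int\eta\dd|D^{s}v|.
\]
Thus $v$ is Lipschitz near $x_{0}$, that is, $x_{0}\notin\Sigma$. If $x_{0}\notin\Sigma$, then $v$ is $C^{1}$ near $x_{0}$, so $x_{0}$ is a Lebesgue point of $\nabla v$. Finally, a Lebesgue point of $\nabla v$ is a Lebesgue point of $\sigma$ with $|\sigma|<1$, so by (a) it lies in no $S_{s}$. This proves (c).
\end{proof}

\subsection{A maximum principle for the slices}
Fix $s$ and write $Z:=S_{s}$.

\begin{lemma}\label{l.max}
Let $\phi$ be $C^{2}$ near $x_{0}\in Z$. If the sum of the $n-1$ smallest eigenvalues of $D^{2}\phi(x_{0})$ is positive, then $\phi|_{Z}$ has no local maximum at $x_{0}$.
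\end{lemma}
\begin{proof}
Suppose it has one. Subtract $|x-x_{0}|^{4}$ and a suitable constant from $\phi$. On a small closed ball $\bar B_{r}(x_{0})\subset B$ we may then assume that the eigenvalue sum is at least $c_{0}>0$, that $\phi(x_{0})>0$, and that $\phi<0$ on $Z\cap\partial B_{r}(x_{0})$. Since $S$ is closed, there is $\lambda>0$ such that
\begin{equation}\label{miss}
\big(\partial B_{r}(x_{0})\cap\{\phi\ge0\}\big)\times[s-\lambda,s+\lambda]\quad\text{does not meet }S.
\end{equation}
Put $h(\tau)=(1-(\tau-s)^{2}/\lambda^{2})_{+}$, and fix $m\ge2$ with $m(p-2)\ge1$. Let $M_{k}$ be the maximum of $\phi\,h^{m}(u_{k})/\theta_{k}$ on $\bar B_{r}(x_{0})$. Since $(x_{0},s)\in S$, we have $M_{k}\to\infty$. By \eqref{miss}, for large $k$ the maximum is attained at an interior point.

At that point $\phi>0$, $h>0$ and $\theta_{k}\le ch^{m}/M_{k}$. In particular $Du_{k}\ne0$, and $\theta_{k}^{p-2}\le cM_{k}^{2-p}h$. The function $M_{k}\theta_{k}-\phi h^{m}(u_{k})$ has a minimum there. Let $L$ be the operator associated with $u_{k}$. Lemma \ref{l.super} and $Lu_{k}=0$ give
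\[
0\ge L(\phi h^{m}(u_{k}))=h^{m}L\phi+2\rho_{k}t_{k}(h^{m})'\ip{D\phi}{e_{k}}+\rho_{k}t_{k}^{2}(h^{m})''\phi.
\]
We have $L\phi\ge c_{0}-c\rho_{k}$, $|(h^{m})'|\le ch^{m-1}$ and $(h^{m})''\ge-ch^{m-1}$. Also $\rho_{k}(1+t_{k}^{2})\le c\theta_{k}^{p-2}$. Hence $0\ge h^{m}(c_{0}-cM_{k}^{2-p})$, which is false for large $k$.
\end{proof}

We need two consequences, of a kind familiar for $(m,h)$-sets \cite{whi,san}. We include their proofs.

\begin{lemma}\label{l.Z}
Let $x_{0}\in Z$ and $B_{10r}(x_{0})\Subset B$.
\begin{enumerate}[\rm(a)]
\item We have $\Ha^{n-1}(Z\cap B_{r}(x_{0}))>0$.
\item There is $\delta_{0}(n)>0$ with the following property. If $Z\cap B_{10r}(x_{0})$ lies in a slab $\{|\ip{x-x_{0}}{\xi}|\le\delta_{0}r\}$ with $|\xi|=1$, then every point of that slab in $B_{3r}(x_{0})$ has distance less than $r$ from $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize $x_{0}=0$ and $r=1$.

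(a) The function $f(y):=\max\{\ip{z}{y}-|z|^{2}/2\colon z\in Z\cap\bar B_{1}\}$ is convex on $\R^{n}$. Let $y\in B_{1/2}$ be a point where it is twice differentiable. Then $x:=Df(y)$ is the point of $Z\cap\bar B_{1}$ nearest to $y$, so $x\in Z\cap B_{1}$.

Suppose that $\ker D^{2}f(y)$ contains a $2$-plane, and let $P$ be the orthogonal projection onto it. For $z\in Z$ near $x$, expand $f$ at $y$ with increment $nP(z-x)$. We get
\[
\ip{z}{y}-|z|^{2}/2+n|P(z-x)|^{2}\le f(y)+o(|z-x|^{2}).
\]
So the left-hand side minus $|z-x|^{2}/2$ has a local maximum on $Z$ at $x$. Its Hessian is $2nP-2\mathbb{I}$, whose $n-1$ smallest eigenvalues sum to $2$. This contradicts Lemma \ref{l.max}.

Hence $D^{2}f$ has rank at least $n-1$ almost everywhere in $B_{1/2}$. By Alexandrov's and Whitney's theorems, $Df$ agrees on a set of positive measure with a $C^{1}$-map of rank at least $n-1$. Near a density point of that set, composition with a suitable projection gives a submersion into $\R^{n-1}$. Submersions map sets of positive measure to sets of positive measure, and (a) follows.

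(b) Let $\xi=e_{n}$. Suppose that a point $z\in B_{3}$ of the slab has $\dist(z,Z)\ge1$. For small $\delta_{0}$ we then have $|x'-z'|\ge1/2$ on $Z\cap B_{10}$. Put $\phi(x):=\exp(-2n|x'-z'|^{2})+4nx_{n}^{2}$. The largest eigenvalue of $D^{2}\phi$ is $8n$. On $Z\cap B_{10}$ the others sum to
\[
\big(16n^{2}|x'-z'|^{2}-4n(n-1)\big)\exp(-2n|x'-z'|^{2})>0.
\]
On $Z\cap\partial B_{9}$ we have $\phi\le\exp(-50n)+4n\delta_{0}^{2}<\exp(-18n)\le\phi(0)$, if $\delta_{0}$ is small. So $\phi|_{Z}$ has a local maximum in $B_{9}$, contradicting Lemma \ref{l.max}.
\end{proof}

\subsection{Construction of the leaves}

\begin{proposition}\label{p.leaf}
Let $x_{0}\in Z$ and $B_{2R}(x_{0})\Subset B$. There is a set $F$, calibrated by $\sigma$ in $B_{R}(x_{0})$, with $x_{0}\in\partial F\subset Z$.
\end{proposition}
\begin{proof}
Balls without an indicated center are centered at $x_{0}$. Put $d:=\dist(\cdot,Z)$.

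\emph{Step 1: good and bad balls.} For small $r$, let $\{x_{i}\}$ be a maximal $r$-separated subset of $Z\cap B_{3R/2}$. The balls $B_{3r}(x_{i})$ cover $B_{R}\cap\{d\le2r\}$, and the balls $B_{12r}(x_{i})$ have bounded overlap. Given $\delta\le\min\{\delta_{0},1/4\}$, call $i$ \emph{good} if the hypothesis of Lemma \ref{l.S}(b) holds at $x_{i}$, and \emph{bad} otherwise. Denote the numbers of good and bad indices by $N_{g}$ and $N_{b}$. Then
\[
N_{b}\,r^{n-2}\le\frac{c}{\eps(\delta)}\int_{B_{2R}\cap\{d<12r\}}|D\sigma|^{2}\dx.
\]
The integral tends to zero with $r$, because $|Z|=0$. We can therefore let $\delta=\delta(r)\to0$ so slowly that
\begin{equation}\label{bad}
N_{b}=o(r^{2-n})\qquad\text{as }r\to0.
\end{equation}

Choose $k=k(r)\ge1/r$ so large that \eqref{flat} holds at every good $x_{i}$. Let $w_{r}$ be the truncation of $(u_{k}-s)/r$ at the levels $\pm1$, and put $E_{r}:=\{|u_{k}-s|<r\}$. By \eqref{area} and \eqref{id}, for every $i$,
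\begin{equation}\label{all}
\int_{B_{3r}(x_{i})}|Dw_{r}|\dx\le cr^{n-1},\qquad0\le|Dw_{r}|-\ip{\sigma_{k}}{Dw_{r}}\le r^{-1}1_{E_{r}}.
\end{equation}
If $i$ is good, then \eqref{flat} confines both $E_{r}$ and $Z$, within $B_{10r}(x_{i})$, to a slab of half-width $\delta r$. Also $w_{r}=\pm1$ on the two sides of this slab. Using Lemma \ref{l.Z}(b), we obtain for good $i$
\begin{equation}\label{good}
\begin{gathered}
E_{r}\cap B_{3r}(x_{i})\subset\{d<r\},\qquad|E_{r}\cap B_{3r}(x_{i})|\le c\delta r^{n},\\
\int_{B_{r}(x_{i})}|Dw_{r}|\dx\ge r^{n-1}/c.
\end{gathered}
\end{equation}
For small $r$ it follows that $\int_{B_{r}(x_{i})}\ip{\sigma_{k}}{Dw_{r}}\dx\ge r^{n-1}/c$ whenever $i$ is good. Now $\ip{\sigma_{k}}{Dw_{r}}\ge0$. So a fixed cut-off $\eta$ between $B_{7R/4}$ and $B_{2R}$ gives
\begin{equation}\label{count}
N_{g}\,r^{n-1}\le c\int\eta\ip{\sigma_{k}}{Dw_{r}}\dx=-c\int w_{r}\ip{\sigma_{k}}{D\eta}\dx\le c.
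\end{equation}

\emph{Step 2: an almost closed, almost calibrated field.} In $B_{R}$ define
\[
\chi:=\min\{1,(2-d/r)_{+}\},\qquad T_{r}:=\chi Dw_{r}.
\]
The curl of $T_{r}$ is $D\chi\wedge Dw_{r}$. By the first property in \eqref{good}, it vanishes in $B_{3r}(x_{i})$ when $i$ is good. Hence \eqref{bad}--\eqref{count} give
\begin{gather}
\|T_{r}\|_{L^{1}(B_{R})}\le c,\qquad\|\operatorname{curl}T_{r}\|_{L^{1}(B_{R})}\le cN_{b}r^{n-2}\to0,\label{T1}\\
\int_{B_{R}}\big(|T_{r}|-\ip{\sigma_{k}}{T_{r}}\big)\dx\le c(\delta N_{g}+N_{b})r^{n-1}\to0.\label{T2}
\end{gather}
Fix a small $\varrho>0$. By Lemma \ref{l.Z}(a), $Z\cap B_{\varrho}$ has positive $(n-1)$-dimensional Hausdorff content. So at least $r^{1-n}/c(\varrho)$ of the points $x_{i}$ lie in $B_{\varrho+r}$. By \eqref{bad} most of them are good. Since $\chi=1$ on $B_{r}(x_{i})$, \eqref{good} yields
\begin{equation}\label{T3}
\liminf_{r\to0}\int_{B_{2\varrho}}|T_{r}|\dx>0.
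\end{equation}

\emph{Step 3: the limit.} On a ball, the homotopy operator of the Poincar\'e lemma can be chosen pointwise dominated by the Riesz potential of order one \cite[\S4]{il}. It is then bounded on $L^{1}$. By \eqref{T1} we can thus write $T_{r}=Df_{r}+o(1)$ in $L^{1}(B_{R})$, with $f_{r}$ bounded in $W^{1,1}(B_{R})$. Along a sequence $r\to0$ we have $f_{r}\to f$ in $L^{1}$, where $f\in BV(B_{R})$ and $\spt Df\subset Z$.

For $0\le\eta\in C_{c}^{\infty}(B_{R})$, \eqref{T2} and $\diver\sigma_{k}=0$ give
\[
\int\eta\dd|Df|\le\lim\int\eta|T_{r}|\dx=-\lim\int f_{r}\ip{\sigma_{k}}{D\eta}\dx=-\int f\ip{\sigma}{D\eta}\dx.
\]
By \eqref{cal}, equality holds throughout. So $f$ is calibrated, and $|T_{r}|\dx$ converges weakly to $|Df|$. By \eqref{T3}, $x_{0}\in\spt Df$.

The coarea formula now provides calibrated sets $\{f>\tau_{j}\}$ whose boundaries lie in $Z$ and come arbitrarily close to $x_{0}$. A subsequential limit of these sets is the required $F$.
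\end{proof}

Since $B$ is arbitrary, Lemma \ref{l.S}(c), Proposition \ref{p.leaf} and Lemma \ref{l.nocross} prove Theorem \ref{t.1}(i), except for its last sentence. For $n\le7$, the leaves through points near $x_{0}$ have uniformly bounded curvature in a fixed ball. They do not cross, so their tangent planes at nearby points are close. Hence, near $x_{0}$, they are minimal graphs over a common ball in the tangent plane at $x_{0}$. The coincidence set of two such graphs is open and closed, so they are equal or disjoint. Thus $\Sigma$ is a minimal lamination.

\subsection{Size estimates}
Let $B_{3R}\Subset\Omega$ and take $B=B_{5R/2}$. Put $U:=B_{2R}\setminus\Sigma$, and now let $d:=\dist(\cdot,\Sigma)$. By part (i) and the density estimates for sets of least perimeter,
\begin{equation}\label{fat}
\Ha^{n-1}_{\infty}(B_{r}(x)\setminus U)\ge r^{n-1}/c(n)\qquad\text{for all }x\notin U,\ r>0.
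\end{equation}
Since $n-1>n-2$, the complement of $U$ is uniformly $2$-fat. The Hardy inequality of Ancona and Lewis \cite{anc,lew} therefore holds in $U$. As $\dist(\cdot,\partial U)\le d$ in $U$, it gives
\begin{equation}\label{hardy}
\int_{U}\frac{\psi^{2}}{d^{2}}\dx\le c(n)\int_{U}|D\psi|^{2}\dx\qquad\text{for }\psi\in W^{1,2}_{0}(U).
\end{equation}

Because $\sigma\in W^{1,2}_{\loc}$, quasi every point is a Lebesgue point of $\sigma$. By \eqref{id}, $g=(1-|\sigma|^{q})^{1/(2q)}$. So Lemma \ref{l.S} shows that the precise representative of $g$ vanishes quasi everywhere on $\Sigma$. If $\eta$ is a cut-off between $B_{R}$ and $B_{2R}$, it follows that $\eta g\in W^{1,2}_{0}(U)$, see \cite[Theorem 9.1.3]{ah}. From \eqref{hardy}, \eqref{cacc2} and $g\le1\le A$ we get
\[
\int_{B_{R}}\frac{R^{2}g^{2}}{d^{2}}\dx\le c\,\bA(v;B_{3R}).
\]
On the other hand,
\[
\Big(\frac{R}{d}\Big)^{2/p}=\Big(\frac{R^{2}g^{2}}{d^{2}}\Big)^{1/p}A(\nabla v)^{1-1/p},
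\]
so \eqref{main} follows from H\"older's inequality. It implies that $r^{-2/p}|B_{R}\cap\{d<r\}|\to0$ as $r\to0$, and hence that $\Ha^{n-2/p}(\Sigma)=0$. This proves (ii).

For (iii), suppose that the balls above are centered at a point of $\Sigma$. Since $v\in W^{1,1}$, \eqref{en} and the almost everywhere convergence give $Du_{k}\to Dv$ in $L^{1}(B)$. Put $g_{\lambda}:=\min\{g,(1+\lambda^{p})^{-1/(2q)}\}$. Passing to the limit in \eqref{cacc} and using the hypothesis,
\[
\int\eta^{2}|Dg_{\lambda}|^{2}\dx\le c\int_{\{|Dv|\ge\lambda\}}|Dv|\dx=o(\lambda^{1-p/2}).
\]
We have $g_{\lambda}^{2}\le\lambda^{1-p}$, and $g_{\lambda}^{2}\approx\lambda^{1-p}$ on $\{|Dv|\le\lambda\}$. So \eqref{hardy}, applied to $\eta g_{\lambda}$, gives
\[
\int_{B_{R}\cap\{|Dv|\le\lambda\}}d^{-2}\dx=o(\lambda^{p/2}).
\]
Let $r=\lambda^{-p/2}$. By \eqref{fat}, $|B_{R}\cap\{d<r\}|\ge r/c$, while $|\{|Dv|>\lambda\}|=o(r)$. The last integral is therefore at least $\lambda^{p/2}/c$, a contradiction. Theorem \ref{t.1} is proved.\qed

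\section{Layers between minimal graphs}\label{s.lay}

\noindent In this section we fill the gap between two minimal graphs with a solution that is vertical on both. We then glue countably many such layers.

\subsection{Interpolating the graphs}
Let $f_{-}<f_{+}$ be minimal graphs over $B'_{1}$, and put $\ell:=f_{+}(0)-f_{-}(0)$. The function $j:=(f_{+}-f_{-})/\ell$ is positive, has $j(0)=1$, and solves a linear uniformly elliptic equation. By Harnack's inequality and interior estimates,
\begin{equation}\label{har}
f_{+}-f_{-}\approx\ell,\qquad|D'f_{+}-D'f_{-}|\le c\ell\qquad\text{in }B'_{1/2}.
\end{equation}
By the interior analyticity estimates \cite[Chapter 5]{mor}, $f_{-}-f_{-}(0)$ and $j$ extend holomorphically to a polydisc about $0$, with radius and bounds depending only on $n$.

Solve the minimal surface equation with the Cauchy data of $f_{-}+aj$ on $\{x_{1}=0\}$, treating $a$ as a further variable. Section \ref{ss.ck} gives a solution $f(x',a)$, holomorphic on a polydisc of radius $r_{1}(n)$, with $f-f_{-}(0)$ uniformly bounded. By uniqueness, if $\ell<r_{1}$ then
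\[
f(\cdot,0)=f_{-},\qquad f(\cdot,\ell)=f_{+}.
\]
Since $\partial_{a}f(0,0)=1$, we can shrink $r_{1}$, depending on $n$ and $p$, so that $|\partial_{a}f-1|\le1/4$ and $D'f$ stays close to the real vector $D'f_{-}(0)$.

\subsection{The layer}
Let $\mathcal{D}_{\vartheta}:=\{\zeta\in\mathbb{C}\colon|\operatorname{Im}\zeta|<\vartheta(2+|\operatorname{Re}\zeta|)\}$ and $\langle\zeta\rangle:=2+|\zeta|$. In $\mathcal{D}_{1/2}$ we have $\operatorname{Re}(9+\zeta^{2})\ge7+(\operatorname{Re}\zeta)^{2}/2$. Hence
\[
\omega(\zeta):=c_{*}(9+\zeta^{2})^{-1/2}\big(\log(9+\zeta^{2})\big)^{-2}
\]
is holomorphic there and has a holomorphic logarithm. It satisfies
\begin{equation}\label{om}
|\omega|\approx\langle\zeta\rangle^{-1}(\log\langle\zeta\rangle)^{-2},\qquad|\omega'/\omega|\le c.
\end{equation}
Choose $c_{*}>0$ so that $\int_{\R}\omega=1$. Put $\beta:=2/(p-2)$ and $c_{p}:=\int_{\R}\omega^{\beta+1}$. Note that $1/(\beta+1)=1-2/p$.

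\begin{lemma}\label{l.layer}
There are $\eps_{0},r_{0}\in(0,1/2)$, depending only on $n$ and $p$, with the following property. Let $\eps,\lambda\in(0,\eps_{0}]$, and let $f_{-}<f_{+}$ be minimal graphs over $B'_{1}$ with
\begin{equation}\label{width}
f_{+}(0)-f_{-}(0)=\ell=c_{p}\,\eps^{\beta}\lambda^{\beta+1}.
\end{equation}
Then there is a smooth function $Y$ on $B'_{r_{0}}\times(0,\lambda)$ such that $\partial_{s}Y>0$ and $Y(x',\cdot)$ increases from $f_{-}(x')$ to $f_{+}(x')$. The relation $u(x',Y(x',s))=s$ defines a regular solution in the layer $\{|x'|<r_{0},\ f_{-}<y<f_{+}\}$. Moreover:
\begin{enumerate}[\rm(a)]
\item $|Du|\ge(\eps\lambda)^{-\beta}/c\ge1$, and $|Du|\to\infty$ at both graphs. Also $\int_{f_{-}}^{f_{+}}|Du|\dd y\approx\lambda$ for each $x'$.
\item $\partial A(Du)$ extends continuously to the two graphs, where it equals their upward unit normals $\nu_{\pm}$. In the layer, $|\partial A(Du)-\nu_{-}(x')|\le c\ell$.
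\item Extended by zero, $\partial_{s}Y$ is smooth on $B'_{r_{0}}\times\R$, with $C^{k}$-norm at most $c(k,\lambda)\eps^{\beta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: the hodograph equation.} Put $\xi=D'Y$, $b=\partial_{s}Y$ and
\[
H(\xi,b):=\big(b^{p}+(1+|\xi|^{2})^{p/2}\big)^{1/p}.
\]
Then $Du=(-\xi,1)/b$, and
\begin{equation}\label{sig}
\partial A(Du)=H^{1-p}(1+|\xi|^{2})^{p/2-1}(-\xi,1)=\big(-\partial_{\xi}H,\ H-\ip{\xi}{\partial_{\xi}H}-b\,\partial_{b}H\big).
\end{equation}
By the chain rule, $u$ is a solution if and only if
\begin{equation}\label{hod}
\diver'(\partial_{\xi}H)+\partial_{s}(\partial_{b}H)=0.
\end{equation}

\emph{Step 2: factoring out the singularity.} We replace $s\in(0,\lambda)$ by $\zeta\in\R$ through $s=\lambda\int_{-\infty}^{\zeta}\omega$. Define
\[
m:=(\eps\lambda\omega)^{\beta},\qquad w:=m^{p/2}=(\eps\lambda\omega)^{\beta+1},\qquad\kappa:=\frac{\eps w'}{w},\qquad a(\zeta):=\frac1\eps\int_{-\infty}^{\zeta}w.
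\]
Then $\partial_{s}=(m/w)\,\eps\partial_{\zeta}$, $\partial_{s}a=m$ and $a(+\infty)=\ell$. In $\mathcal{D}_{1/2}$ these functions are holomorphic, with $|w|+|a|\le c\ell$ and $|\kappa|\le c\eps$. We look for a solution of the form
\[
Y=f(x',a(\zeta))+w(\zeta)\gamma(x',\zeta).
\]
This gives
\[
\xi=D'f+wD'\gamma,\qquad b=mJ,\qquad J:=\partial_{a}f+\eps\partial_{\zeta}\gamma+\kappa\gamma,
\]
and $H^{p}=w^{2}J^{p}+(1+|\xi|^{2})^{p/2}$. For complex vectors, $|\xi|^{2}$ stands for $\sum\xi_{i}^{2}$.

So $\partial_{\xi}H$ is a holomorphic function of $(D'f,D'\gamma,J,w)$, as long as $|J-1|<3/4$, $D'\gamma$ is bounded and $w$ is small. Separating its value at $w=0$, we write
\[
\partial_{\xi}H=\frac{D'f}{\sqrt{1+|D'f|^{2}}}+w\,Q(D'f,D'\gamma,J,w),
\]
with $Q$ holomorphic. The first term is divergence-free in $x'$, because each $f(\cdot,a)$ is minimal. Next, $\partial_{b}H=m^{p-1}H^{1-p}J^{p-1}$ and $m^{p}=w^{2}$. Thus both terms of \eqref{hod} contain the factor $w$, and the equation reduces to
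\begin{equation}\label{red}
\diver'Q+\big(\eps\partial_{\zeta}+(2-2/p)\kappa\big)\big(H^{1-p}J^{p-1}\big)=0.
\end{equation}

\emph{Step 3: solving \eqref{red}.} Fix $\zeta_{0}\in\mathcal{D}_{1/4}$, and use the variables $x'$ and $(\zeta-\zeta_{0})/\eps$. In these variables \eqref{red} is a quasilinear second order equation for $\gamma$. If $\eps_{0}$ is small, its coefficients are holomorphic and bounded on a fixed polydisc, uniformly in $\zeta_{0},\eps,\lambda$ and $f_{\pm}$. The coefficient of $\partial_{1}^{2}\gamma$ is $\partial_{\xi_{1}}^{2}H$. It is close to the corresponding second derivative of $\sqrt{1+|\xi|^{2}}$ at $D'f_{-}(0)$, and so it stays away from zero.

Apply Section \ref{ss.ck} with $\gamma=\partial_{1}\gamma=0$ on $\{x_{1}=0\}$. By uniqueness, the local solutions fit together and are real at real points. We obtain a holomorphic solution $\gamma$ for $|x'|<2r_{0}$ and $\zeta\in\mathcal{D}_{1/4}$. After shrinking $r_{0}$, the vanishing Cauchy data give
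\[
|\gamma|+|D'\gamma|\le1,\qquad|J-1|\le1/2.
\]

\emph{Step 4: the properties.} As $\zeta\to\pm\infty$ we have $Y\to f_{\pm}$ in $C^{1}(B'_{r_{0}})$. Also $|Du|\approx1/m$ and $|Du|\,\partial_{s}Y\approx1$, which gives (a). By \eqref{sig}, $\partial A(Du)$ differs by $O(w)$ from the upward normal of $f(\cdot,a(\zeta))$. This gives (b).

For (c), recall that $\partial_{s}=(\lambda\omega)^{-1}\partial_{\zeta}$, and use Cauchy's estimates on a decreasing sequence of sets $\mathcal{D}_{\vartheta}$. Each $\partial_{\zeta}$ gains a factor $\langle\zeta\rangle^{-1}$. By \eqref{om}, each $\partial_{s}$ then costs at most $c\lambda^{-1}(\log\langle\zeta\rangle)^{2}$. Hence, for real $\zeta$,
\[
|(D')^{l}\partial_{s}^{k}(mJ)|\le c(k,l)\,\lambda^{-k}(\eps\lambda)^{\beta}\langle\zeta\rangle^{-\beta}(\log\langle\zeta\rangle)^{2k}.
\]
The right-hand side is bounded by $c(k,l,\lambda)\eps^{\beta}$, and it tends to zero as $\zeta\to\pm\infty$.
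\end{proof}

\subsection{Gluing}\label{ss.glue}
Let $K\subset\R$ be a compact null set with at least two points. Let $\{f_{a}\}_{a\in K}$ be disjoint minimal graphs over $B'_{1}$ with $f_{a}(0)=a$. Denote the bounded gaps of $K$ by $(a_{i},a_{i}+\ell_{i})$, and assume that
\begin{equation}\label{sum}
\ell_{i}=c_{p}\,\eps_{i}^{\beta}\lambda_{i}^{\beta+1},\qquad\eps_{i},\lambda_{i}\in(0,\eps_{0}],\qquad\sum_{i}\lambda_{i}<\infty.
\end{equation}
Put $U:=\{|x'|<r_{0},\ f_{\min K}<y<f_{\max K}\}$. Let $\Gamma$ be the union of the graphs within $U$. By \eqref{har}, $|\Gamma|=0$.

Let $u_{i}$ be the solution of Lemma \ref{l.layer} in the $i$-th layer $\mathcal{L}_{i}$, extended by $0$ below and by $\lambda_{i}$ above. Given a finite measure $\mathfrak{m}\ge0$ on $K$, define
\begin{equation}\label{v}
v(x',y):=\sum_{i}u_{i}(x',y)+\mathfrak{m}\big(\{a\in K\colon f_{a}(x')<y\}\big).
\end{equation}
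By Lemma \ref{l.layer}(a), the series converges uniformly and in $W^{1,1}(U)$. Define $\sigma:=\partial A(Du_{i})$ in $\mathcal{L}_{i}$, and let $\sigma$ be the upward unit normal on each graph. The second term in \eqref{v} is a superposition of characteristic functions of epigraphs. Therefore
\begin{equation}\label{ds}
\sigma=\partial A(\nabla v)\ \text{ a.e.},\qquad D^{s}v=\sigma|D^{s}v|,\qquad\{|\sigma|=1\}=\Gamma.
\end{equation}

\begin{proposition}\label{p.glue}
The function $v$ is a local minimizer in $U$ with singular set $\Gamma$. Let $\Omega\Subset U$ be a Lipschitz domain with outer normal $\nu$, and suppose that
\begin{equation}\label{bc}
|v_{0}-v|=(v_{0}-v)\ip{\sigma}{\nu}\qquad\Ha^{n-1}\text{-a.e. on }\partial\Omega,
\end{equation}
where $v$ stands for the inner trace. Then $v$ is the unique generalized minimizer in $\Omega$ with datum $v_{0}$.
\end{proposition}
\begin{proof}
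By \eqref{har} and Lemma \ref{l.layer}(b), $\sigma$ is continuous. For $\varphi\in C_{c}^{\infty}(U)$, let $I(a)$ be the surface integral of $\varphi$ over the graph of $f_{a}$. By \eqref{har}, $I$ is Lipschitz on $K$. The divergence theorem in each layer, together with $|K|=0$, gives
\[
\int_{U}\ip{\sigma}{D\varphi}\dx=\sum_{i}\big(I(a_{i}+\ell_{i})-I(a_{i})\big)=I(\max K)-I(\min K)=0.
\]
So $\diver\sigma=0$. Put $\theta=1/A(\nabla v)$. By convexity and \eqref{id}, the value of \eqref{dir} at any $w\in BV(\Omega)$ is at least
\[
\int_{\Omega}\theta^{p-1}\dx+\int_{\Omega}\ip{\sigma}{{\rm d}Dw}+\int_{\partial\Omega}(v_{0}-w)\ip{\sigma}{\nu}\dd\Ha^{n-1}.
\]
By the Gauss--Green formula, this quantity does not depend on $w$. By \eqref{ds} and \eqref{bc}, equality holds for $w=v$. Hence $v$ is a generalized minimizer. Taking for $v_{0}$ the trace of $v$ shows that it is a local minimizer in $U$.

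For any other minimizer $w$, equality forces $\nabla w=\nabla v$ almost everywhere and $|D^{s}w|(\Omega\setminus\Gamma)=0$. It also forces $w=v_{0}=v$ on $\partial\Omega\setminus\Gamma$. So $w-v$ is constant on each component of $\Omega\setminus\Gamma$. The layers are connected and are not contained in $\Omega$, so each component has a boundary point in $\partial\Omega\setminus\Gamma$. Near that point the trace of $w-v$ vanishes. Thus $w=v$.

Finally, $v$ is smooth off $\Gamma$, and $|\nabla v|$ blows up at every graph that bounds a layer. These graphs are dense in $\Gamma$, so $\Gamma$ is the singular set.
\end{proof}

\section{Proofs of Theorems \ref{t.2} and \ref{t.3}}\label{s.fin}

\noindent It remains to choose the parameters in Section \ref{ss.glue}. Fixing $\eps_{i}$ gives the largest singular sets. Letting $\eps_{i}\to0$ rapidly gives smooth boundary values.

\subsection{Prescribed singular sets}
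If $\eps_{i}=\eps_{0}$, then \eqref{width} reads $\lambda_{i}=c\,\ell_{i}^{1-2/p}$. So, when $K$ has small diameter, \eqref{sum} can be satisfied as soon as
\begin{equation}\label{gap}
\sum_{i}\ell_{i}^{1-2/p}<\infty.
\end{equation}
With $\mathfrak{m}=0$, the resulting minimizer is continuous and of class $W^{1,1}$.

\begin{proof}[Proof of Theorem \ref{t.2}]
(i) After a rigid motion and a dilation, $x_{0}=0$ and $\Sigma$ agrees near $0$ with a union of disjoint minimal graphs over $B'_{1}$. We may add to this family all its limits, which remain disjoint by Harnack's inequality. For a small $\delta$, keep only the graphs with $|f(0)|\le\delta$. Then add the translate of the highest one by $\delta$, and that of the lowest one by $-\delta$. By \eqref{har}, the union is unchanged near $0$.

Let $K$ be the compact set of the values $f(0)$. Since $\dist(\cdot,\Sigma)^{-2/p}$ is integrable near $0$, the set $\Sigma$ is null there, and \eqref{har} gives $|K|=0$. Above $B'_{\delta}$, the $i$-th layer has volume comparable to $\ell_{i}$, and its points lie within $c\ell_{i}$ of $\Sigma$. So the integrability also gives \eqref{gap}. Now apply Proposition \ref{p.glue}.

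(ii) We first find a compact null set $K_{0}$ of dimension $d-n+1$ satisfying \eqref{gap}. For $d=n-1$, take a point. The self-similar Cantor set with two pieces and ratio $\varrho<1/2$ has dimension $\log2/\log(1/\varrho)$. It satisfies \eqref{gap} when $2\varrho^{1-2/p}<1$. This covers $n-1<d<n-2/p$. For $d=n-2/p$, take Cantor sets whose dimensions increase to $1-2/p$. Place a copy of the $j$-th one in $[2^{-j},3\cdot2^{-j-1}]$, so small that its sum in \eqref{gap} is at most $2^{-j}$, and add the point $0$.

After a translation and a dilation, $0\in\Omega\Subset B'_{r_{0}}\times(-\delta,\delta)$, with $\delta$ small. Scale $K_{0}$ so that $\{0\}\times K_{0}\subset\Omega$. Apply Proposition \ref{p.glue} with $K=K_{0}\cup\{\pm\delta\}$, $f_{a}\equiv a$ and $v_{0}=v$. The singular set is $\Omega\cap(\R^{n-1}\times K_{0})$, which has dimension $d$.
\end{proof}

\subsection{Smooth domains and smooth data}

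\begin{proof}[Proof of Theorem \ref{t.3}]
\emph{Step 1: a smooth hodograph function.} Put $s_{0}=\eps_{0}/2$ and fix $0<r<\min\{r_{0},s_{0}\}$. Let $C_{0}\subset(s_{0},s_{0}+r)$ be compact and nonempty, and put $C:=C_{0}\cup\{0,\eps_{0}\}$. Denote the bounded gaps of $C$ by $(s_{i},s_{i}+\lambda_{i})$, $i\ge1$.

For parameters $\eps_{i}\in(0,\eps_{0}]$, define $\ell_{i}$ by \eqref{width}. Let $Y_{i}$ be given by Lemma \ref{l.layer} for the graphs $f_{-}\equiv0$ and $f_{+}\equiv\ell_{i}$. By part (c) of that lemma, we can take $\eps_{i}$ so small that $\|\partial_{s}Y_{i}\|_{C^{i}}\le2^{-i}$. Then
\[
Y(x',s):=\int_{0}^{s}\sum_{i}\partial_{s}Y_{i}(x',\tau-s_{i})\dd\tau
\]
is smooth on $B'_{r_{0}}\times\R$, and $\partial_{s}Y>0$ for $s\in(0,\eps_{0})\setminus C$.

For $s\in C$, the value $y(s):=Y(x',s)$ is the sum of the $\ell_{i}$ over the gaps to the left of $s$. In particular it does not depend on $x'$. The set $K:=y(C)$ is compact and null, and its gaps have lengths $\ell_{i}$. Let $\mathfrak{m}$ be the image under $y$ of Lebesgue measure on $C$. Define $v$ by \eqref{v}, with $f_{a}\equiv a$, using translates of the layers just chosen. By construction,
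\begin{equation}\label{inv}
v(x',Y(x',s))=s\qquad\text{for }s\in(0,\eps_{0})\setminus C.
\end{equation}
If $C$ is nowhere dense, then $Y$ is strictly increasing in $s\in(0,\eps_{0})$. In that case $v$ is continuous and \eqref{inv} holds for all such $s$.

\emph{Step 2: the domain and the datum.} Put $h(x')=(r^{2}-|x'|^{2})^{1/2}$ and
\[
\Omega:=\big\{|x'|<r,\ Y(x',s_{0}-h(x'))<y<Y(x',s_{0}+h(x'))\big\}\Subset U.
\]
The boundary of $\Omega$ is the image of the sphere $\{|x'|^{2}+(s-s_{0})^{2}=r^{2}\}$ under $\Psi(x',s):=(x',Y(x',s))$. The two open hemispheres are mapped onto disjoint smooth graphs. Near the equator $\Psi$ is a diffeomorphism, because $s_{0}\notin C$. So $\Psi$ embeds the sphere smoothly, and $\Omega$ is a smooth domain.

The relation $v_{0}\circ\Psi=s$ defines a smooth function on $\partial\Omega$, which we extend smoothly to $\bar\Omega$. If $C$ is nowhere dense, then $v=v_{0}$ on $\partial\Omega$, so \eqref{bc} holds. Note also that $\Omega$ contains the compact cylinder
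\[
V:=\bar B'_{r'}\times[y(\min C_{0}),y(\max C_{0})]
\]
for some $r'>0$ that does not depend on the $\eps_{i}$.

\emph{Step 3: the choice of $C_{0}$.} In each case below, Proposition \ref{p.glue} shows that $v$ is the unique generalized minimizer.

(a) Let $C_{0}$ be a Cantor set of positive measure. Then $v$ is continuous, while $|D^{s}v|(V)=|B'_{r'}|\,|C_{0}|>0$. So $D^{s}v$ is a nonzero Cantor part.

(b) Let $C_{0}=[s_{-},s_{+}]$ with $s_{-}<s_{+}$. Then $v$ jumps from $s_{-}$ to $s_{+}$ across the hyperplane $\{y=y(s_{-})\}$, which meets $\Omega$. We have $v=v_{0}$ on $\partial\Omega$, except on the flat part of the upper graph where $s_{0}+h\in C_{0}$. There $\nu=e_{n}=\sigma$, and the inner trace of $v$ is $s_{-}\le v_{0}$. So \eqref{bc} holds.

(c) Let $C_{0}$ consist of a strictly monotone sequence and its limit. Then $\mathfrak{m}=0$, so $v\in C(\bar\Omega)\cap(v_{0}+W^{1,1}_{0}(\Omega))$. Infinitely many layers $\mathcal{L}_{i}$ cross $V$. On each of them, Lemma \ref{l.layer}(a) gives
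\[
|Dv|\ge(\eps_{i}\lambda_{i})^{-\beta}/c,\qquad\int_{V\cap\mathcal{L}_{i}}|Dv|\dx\ge\lambda_{i}/c.
\]
Moreover, $v$ increases by $\lambda_{i}$ over a vertical segment of length $\ell_{i}$. The $\lambda_{i}$ are fixed, and we are free to decrease the $\eps_{i}$. We can thus arrange that $\int_{V\cap\mathcal{L}_{i}}\Phi(|Dv|)\dx\ge1$ and $\lambda_{i}\ge i\,\varpi(\ell_{i})$ for all these layers. This proves (c).
\end{proof}

\begin{remark}\label{r.mu}
The degeneracy of $A$ at the origin plays no role in the examples, since they all satisfy $|\nabla v|\ge1$. Choose a smooth radial integrand with positive definite Hessian whose gradient agrees with $\partial A$ for $|z|\ge1$. It is $\mu$-elliptic on all of $\R^{n}$, with $\mu=p+1$, and the proof of Proposition \ref{p.glue} applies to it with the same $\sigma$. Hence, for every $\mu>3$, Theorems \ref{t.2} and \ref{t.3} hold for a smooth, radial, $\mu$-elliptic integrand.
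\end{remark}

\end{document}
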